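\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\G}{\Gamma}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\calA}{\mathcal A}
\newcommand{\calC}{\mathcal C}
\newcommand{\calF}{\mathcal F}
\newcommand{\calK}{\mathcal K}
\newcommand{\calN}{\mathcal N}
\newcommand{\calT}{\mathcal T}
\newcommand{\frakD}{\mathfrak D}
\newcommand{\frakd}{\mathfrak d}
\newcommand{\frakR}{\mathfrak R}
\newcommand{\frakr}{\mathfrak r}
\newcommand{\ep}{\epsilon}
\newcommand{\Dil}{\operatorname{Dil}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Mod}{\operatorname{Mod}}
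\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\CV}{\operatorname{CV}}
\newcommand{\CAT}{\operatorname{CAT}}

\title[Bochi inequalities]{Bochi inequalities for Teichm\"uller space, Outer space and rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the growth of long products of mapping classes and of free group automorphisms. Breuillard and Fujiwara raised the problem of extending the Berger--Wang identity for the joint spectral radius to Teichm\"uller space and Outer space. We prove the identity in both spaces, in a uniform form: products of length at most $k$ determine the joint stable length of any finite set up to an error $C/k$, with $C$ independent of the set. We deduce this from a Bochi inequality for dominant rational maps in arbitrary dimension. The method also shows that a finitely generated semigroup of such maps either contains an element of dynamical degree greater than $1$ or has polynomially bounded degree growth. Finally, we show that the Teichm\"uller metric is coarsely injective, and we use this to determine joint minimal displacements up to an additive constant.
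\end{abstract}
\maketitle

\section{Introduction}

\subsection{Teichm\"uller space and Outer space}
Let $(X,d_X)$ be a metric space, where $d_X$ is allowed to be asymmetric, and let $S$ be a finite set of isometries of $X$. (Sets of maps are always assumed to be non-empty.) Write $S^n$ for the set of products of $n$ elements of $S$. The fastest rate at which these products move a point $x$ is the \emph{joint stable length}
\[
\frakD_X(S):=\lim_{n\to\infty}\frac1n\max_{g\in S^n}d_X(x,gx).
\]
For $S=\{g\}$ this is the stable translation length $\ell_X[g]$. In general we have $\frakd_k(S)\le \frakD_X(S)\le L_X(S)$ for all $k\geq1$, where
\[
\frakd_k(S):=\max_{1\le j\le k}\ \max_{g\in S^j}\frac{\ell_X[g]}{j}
\quad\text{and}\quad
L_X(S):=\inf_{x\in X}\max_{s\in S}d_X(x,sx).
\]
The last quantity is called the \emph{joint minimal displacement}.

The model for $\frakD_X(S)$ is the logarithm of the joint spectral radius of a set of matrices \cite{RS}. Berger and Wang \cite{BW} showed that the joint spectral radius is determined by the eigenvalues of products. In the present notation their identity reads
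\begin{equation}\label{eq.BW}
\frakD_X(S)=\lim_{k\to\infty}\frakd_k(S).
\end{equation}
Bochi \cite{bochi} proved the stronger statement that products of bounded length suffice up to a bounded error, both bounds depending only on the dimension. For Gromov hyperbolic spaces, \eqref{eq.BW} is due to Oreg\'on-Reyes \cite{OR} and the analogue of Bochi's inequality is due to Breuillard and Fujiwara \cite{BF}. The latter authors also showed that \eqref{eq.BW} holds in symmetric spaces of non-compact type and fails in Euclidean spaces. In \cite[Sec.~1.1]{BF} they raise the problem of studying Berger--Wang identities and the joint minimal displacement in Teichm\"uller space and in Outer space.

Outside of the cases of lowest complexity these spaces are not hyperbolic. If the semigroup generated by $S$ contains independent strongly contracting elements, one can close up long products by appending a word from a fixed finite list (compare \cite{WXY} and \cite[Prop.~3.1]{CR}). The resulting constants depend on $S$, however, and the argument does not apply to reducible sets. Our first result needs no assumption on $S$ and is uniform in $S$.

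Throughout, $\Sigma$ is an orientable surface of finite type and negative Euler characteristic whose Teichm\"uller space $\calT(\Sigma)$ is not a point. We write $\CV_r$ for the Outer space of the free group $F_r$, $r\ge2$.

\begin{theorem}\label{thm.main}
Let $X$ be $\calT(\Sigma)$ with the Teichm\"uller metric or the Thurston metric, or $\CV_r$ with the Lipschitz metric. Let $G$ be the mapping class group $\Mod(\Sigma)$ or $\Out(F_r)$ accordingly. There exist $N,C>0$, depending only on $X$, such that the following hold for every finite set $S\subset G$.
\begin{enumerate}
\item For all $k\ge N$ we have
\[
\frakd_k(S)\le\frakD_X(S)\le \frakd_k(S)+\frac Ck .
\]
In particular, the Berger--Wang identity \eqref{eq.BW} holds.
\item For each $x\in X$ there is $c=c(S,x)$ such that for all $n\geq1$ we have
\[
0\le \max_{g\in S^n}d_X(x,gx)-n\,\frakD_X(S)\le C\log n+c .
\]
\end{enumerate}
\end{theorem}

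For a mapping class $g$, the number $\ell_X[g]$ is the logarithm of the largest stretch factor of a pseudo-Anosov component of $g$, and it is $0$ if there is no such component. So the stretch factors of short words control the growth of all words. Dehn twists show that the logarithm in (2) is necessary.

We next turn to the joint minimal displacement. A metric space is \emph{coarsely injective} if there is $\delta\ge0$ with the following property: for any family of points $x_j$ and numbers $r_j\geq0$ with $d(x_j,x_k)\le r_j+r_k$ for all $j,k$, the closed balls $B(x_j,r_j+\delta)$ have a common point. Haettel, Hoda and Petyt \cite{HHP} showed that hierarchically hyperbolic spaces, such as $\calT(\Sigma)$, are quasi-isometric to coarsely injective spaces. A quasi-isometry distorts translation lengths by a multiplicative factor, so we need the property for the Teichm\"uller metric itself.

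\begin{theorem}\label{thm.displacement}
The space $X=\calT(\Sigma)$ with the Teichm\"uller metric is coarsely injective. Moreover, there exist $N,C>0$ depending only on $\Sigma$ such that
\[
\frakd_N(S)\le L_X(S)\le \frakd_N(S)+C
\]
for every finite set $S\subset\Mod(\Sigma)$ with $S=S^{-1}$.
\end{theorem}

Since $L_X(S)=L_X(S\cup S^{-1})$, this determines the joint minimal displacement of every finite set up to an additive constant. The inequality is false in general if $S\neq S^{-1}$, see Remark \ref{rmk.example}. We do not know whether it has an analogue in Outer space.

\subsection{General automorphism groups}
Theorem \ref{thm.main} is a case of a result about outer automorphisms. Let $\G$ be an infinite $\CAT(0)$ group with a word length $|\cdot|$, and let $\ell[g]=\lim_n|g^n|/n$. The \emph{dilation} of $\phi\in\Out(\G)$ is
\[
\|\phi\|:=\sup_{\ell[g]>0}\frac{\ell[\phi(g)]}{\ell[g]} .
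\]
For a finite set $S\subset\Out(\G)$ we define
\begin{equation}\label{eq.defR}
\frakR(S):=\lim_{n\to\infty}\sup_{\phi\in S^n}\|\phi\|^{1/n}
\quad\text{and}\quad
\frakr_k(S):=\max_{1\le j\le k}\ \sup_{\phi\in S^j}\lambda(\phi)^{1/j},
\end{equation}
where $\lambda(\phi):=\frakR(\{\phi\})$ is the exponential growth rate of $\phi$.

\begin{theorem}\label{thm.out}
Let $\G$ be an infinite $\CAT(0)$ group that embeds as an undistorted subgroup of a finitely generated right-angled Coxeter group. There exist $N,C>0$ such that every finite set $S\subset\Out(\G)$ satisfies
\[
\frakR(S)\le e^{C/k}\,\frakr_k(S)\ \text{ for all }k\ge N,
\quad\text{and}\quad
\max_{\phi\in S^n}\|\phi\|=O\big(n^C\,\frakR(S)^n\big).
\]
\end{theorem}

The theorem applies to:
\begin{enumerate}
\item free groups and closed orientable hyperbolic surface groups, which have finite index in right-angled reflection groups (see \cite{scott});
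\item right-angled Coxeter groups and right-angled Artin groups \cite{DJ}; and,
\item fundamental groups of compact special cube complexes \cite{HW}.
\end{enumerate}

\subsection{Rational maps}
The uniformity in these results comes from algebraic geometry. Let $V$ be a projective variety of dimension $d\geq1$ over an algebraically closed field and let $H$ be an ample class. The \emph{degree} of a dominant rational map $f:V\dashrightarrow V$ is the intersection number $\deg_Hf=(f^*H\cdot H^{d-1})$. A set $S$ of such maps is \emph{bounded} if their degrees are bounded. For a bounded set we define $\frakR(S)$ and $\frakr_k(S)$ by \eqref{eq.defR}, with the degree in place of the dilation. Then $\lambda(f)$ is the \emph{first dynamical degree} of $f$.

\begin{theorem}\label{thm.rational}
For each $d\ge1$ there exists $C_d>0$ such that the following holds. If $S$ is a bounded set of dominant rational self-maps of a projective variety of dimension $d$, then
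\[
\frakr_k(S)\le \frakR(S)\le e^{C_d/k}\,\frakr_k(S)\quad\text{for all }k\ge N_d:=2^{d-1}d .
\]
\end{theorem}

For birational maps of surfaces this follows from \cite{BF} and the action on an infinite dimensional hyperbolic space studied by Cantat \cite{cantat}. We are not aware of an earlier result of this kind in higher dimensions, even without uniformity. We also control the subexponential part of the growth.

\begin{theorem}\label{thm.growth}
For each $d\ge1$ there exists $a_d>0$ such that the following holds. If $S$ is as in Theorem \ref{thm.rational}, then there is $c=c(S,H)>0$ such that
\[
c^{-1}\,\frakR(S)^n\le\sup_{f\in S^n}\deg_Hf\le c\,n^{a_d}\,\frakR(S)^n\quad\text{for all }n\ge1 .
\]
\end{theorem}

For the iterates of one map, an upper bound of this form was recently proved in every codimension by Hu \cite{hu}, building on work of Hu and Jiang \cite{HJ}. The new content of Theorem \ref{thm.growth} is that it applies to semigroups, whose degree sequences were considered by Urech \cite{urech}. Combining the two theorems gives the following dichotomy.

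\begin{corollary}
Let $S$ be a finite set of dominant rational self-maps of a projective variety of dimension $d$. Either some product of elements of $S$ has first dynamical degree greater than $1$, or $\max_{f\in S^n}\deg_Hf=O(n^{a_d})$.
\end{corollary}

\begin{remark}
The constants $C_d$ and $a_d$ do not depend on the variety or on the field. As in Bochi's original theorem, they come from a compactness argument and we do not make them explicit.
\end{remark}

\subsection{Ideas behind the proofs}
We start from the method that Cantrell and Reyes \cite{CR} used to prove approximate marked length spectrum rigidity. They view a dilation with respect to a word metric as a joint stable length. An inequality of Bochi type then reads it off from the short conjugacy classes, and applying that inequality to powers of the generating set gives an error of order $1/k$.

We use this idea at two levels. Inside $\G$, it shows that $\|\phi\|$ is governed by the images of finitely many conjugacy classes. We express their lengths as degrees of traces and find that $\|\phi\|$ is comparable to the degree of $\phi$ acting on a character variety. (Relations between stretch factors and degree growth on character varieties appear in the work of Cantat and Loray \cite{CL} and of Hadari \cite{hadari}.) Inside $\Out(\G)$, no inequality of Bochi type was available, and Theorem \ref{thm.rational} supplies one.

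To prove that theorem we treat nef divisor classes as length functions and define dilations between them. The outline follows the proof of Bochi's inequality in \cite[Sec.~1]{breuillard}: choose an almost extremal norm, pass to a limit of counterexamples, and apply a nilpotency theorem. Our space of classes is infinite dimensional, so each step needs a substitute. John's ellipsoid is replaced by a class of almost maximal volume. The limit object is a semilattice, and Siu's inequality bounds its height by $\dim V$. To pass from the limit back to dynamical degrees we use a recursive inequality, a technique due to Xie \cite{xie}.

\subsection*{Organisation}
Section \ref{sec.prelim} collects the facts we need about divisor classes, Teichm\"uller space and Outer space. Theorems \ref{thm.rational} and \ref{thm.growth} are proved in Section \ref{sec.rational} and Theorem \ref{thm.out} in Section \ref{sec.out}. Section \ref{sec.teich} contains the proofs of Theorems \ref{thm.main} and \ref{thm.displacement}.

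\section{Preliminaries}\label{sec.prelim}

\subsection{Divisor classes on birational models}
Varieties are reduced and irreducible. Let $V$ be a projective variety of dimension $d\geq 1$. A \emph{model} of $V$ is a normal projective variety $V'$ with a birational morphism to $V$. Let $\calN(V)$ be the direct limit, over all models and under pullback, of the spaces of real Cartier divisors modulo numerical equivalence. Any finitely many classes in $\calN(V)$ are represented on a common model. Intersection numbers, nefness and pseudo-effectivity do not depend on the choice of this model.

We write $A\le B$ if $B-A$ is pseudo-effective. A \emph{polarisation} is a nef class $M$ with $(M^d)>0$. We use the following standard facts, see \cite{dang,DF}. The second is \cite[Thm.~2.2.15]{laz}, extended to real classes by continuity, and it holds in any characteristic.
\begin{enumerate}
\item[(P1)] Nef classes are pseudo-effective. If $A\le A'$ and $B_2,\dots,B_d$ are nef, then $(A\cdot B_2\cdots B_d)\le(A'\cdot B_2\cdots B_d)$.
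\item[(P2)] (Siu's inequality.) If $A$ is nef and $M$ is a polarisation, then
\[
A\le d\,\frac{(A\cdot M^{d-1})}{(M^d)}\,M .
\]
\item[(P3)] A dominant rational self-map $f$ induces a linear map $f^*$ of $\calN(V)$ that preserves nef classes and the order $\le$. We have $(f\circ g)^*=g^*f^*$, and $f^*$ multiplies intersection numbers by a positive integer.
\end{enumerate}

\subsection{Dilations and degrees}
For a nef class $A$ and a polarisation $M$ we set
\[
\Dil(A,M):=\min\{\eta\ge0 : A\le\eta M\}.
\]
We put $\|f\|_M:=\Dil(f^*M,M)$ and $\|S\|_M:=\sup_{f\in S}\|f\|_M$. By (P1) and (P2),
\begin{equation}\label{eq.degnorm}
\frac{(f^*M\cdot M^{d-1})}{(M^d)}\le\|f\|_M\le d\,\frac{(f^*M\cdot M^{d-1})}{(M^d)} .
\end{equation}
By (P1) and (P3) we have $1\le\|f\circ g\|_M\le\|f\|_M\|g\|_M$. If $M'$ is another polarisation, then $\|f\|_{M'}\le\Dil(M',M)\Dil(M,M')\|f\|_M$. Hence for every bounded set $S$ and every polarisation $M$,
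\begin{equation}\label{eq.fekete}
1\le\frakr_k(S)\le\frakR(S)=\lim_{n\to\infty}\|S^n\|_M^{1/n}=\inf_{n\geq1}\|S^n\|_M^{1/n},
\end{equation}
and $\frakR(S^n)=\frakR(S)^n$. We let $S^0$ consist of the identity.

\subsection{Metrics on Teichm\"uller space and Outer space}
A \emph{curve} is the isotopy class of a non-trivial, non-peripheral simple closed curve on $\Sigma$. For $x\in\calT=\calT(\Sigma)$, let $\ell_x(\gamma)$ be the hyperbolic length of the curve $\gamma$. Its extremal length $\Ext_x(\gamma)$ is the reciprocal of the supremum of the moduli of embedded annuli with core $\gamma$. For a \emph{weighted curve} $w\gamma$, $w>0$, we set $\Ext_x(w\gamma)=w^2\Ext_x(\gamma)$. The geometric intersection number $i(\cdot,\cdot)$ is extended homogeneously in each variable.

The Teichm\"uller metric \cite{kerckhoff} and the Thurston metric \cite{thurston} are given by
\begin{equation}\label{eq.metrics}
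d_{\rm T}(x,y)=\frac12\log\sup_\gamma\frac{\Ext_y(\gamma)}{\Ext_x(\gamma)}
\quad\text{and}\quad
d_{\rm Th}(x,y)=\log\sup_\gamma\frac{\ell_y(\gamma)}{\ell_x(\gamma)},
\end{equation}
where $\gamma$ ranges over curves. The space $(\calT,d_{\rm T})$ is proper and homeomorphic to $\R^D$ for some $D$. Its geodesics are unique and depend continuously on their endpoints. We also need the following facts.
\begin{enumerate}
\item[(T1)] (Minsky \cite[Lem.~5.1]{minsky}.) Weighted curves $\alpha,\beta$ satisfy $i(\alpha,\beta)^2\le\Ext_x(\alpha)\Ext_x(\beta)$ for all $x\in\calT$.
\item[(T2)] (Lenzhen--Rafi \cite[Thm.~A]{LR}.) There is $K=K(\Sigma)\geq1$ such that $\Ext_y(\alpha)\le K\max\{\Ext_x(\alpha),\Ext_z(\alpha)\}$ for all weighted curves $\alpha$ and all $y$ on the Teichm\"uller geodesic from $x$ to $z$.
\end{enumerate}

A point $x\in\CV_r$ is a marked metric graph of volume $1$. It defines a length function $\ell_x$ on the conjugacy classes of $F_r$, and the Lipschitz metric is $d(x,y)=\log\sup_{g\ne1}\ell_y[g]/\ell_x[g]$, see \cite{FM}. In all cases we use left actions, so that $\ell_{\phi x}=\ell_x\circ\phi^{-1}$.

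\section{Uniform inequalities for rational maps}\label{sec.rational}

In this section we prove Theorems \ref{thm.rational} and \ref{thm.growth}. Both follow from the next result. Recall that $N_d=2^{d-1}d$.

\begin{proposition}\label{prop.key}
For all $d\ge1$ and $\eta>0$ there exists $\ep=\ep(d,\eta)>0$ such that the following holds. Let $M$ be a polarisation of a projective variety of dimension $d$, let $S$ be a set of dominant rational self-maps and let $t>0$. If $\|S\|_M\le t$ and $\frakr_{N_d}(S)\le\ep t$, then $\|S^d\|_M\le\eta\, t^d$.
\end{proposition}

We need three lemmas. By a \emph{semilattice} we mean a partially ordered set with a least element $0$ and a greatest element $1$, in which any two elements $u,v$ have a least upper bound $u\vee v$. It has \emph{height at most $d$} if every chain has at most $d+1$ elements. An \emph{endomorphism} is a self-map preserving $0$ and $\vee$, and hence the order. It is \emph{nilpotent} if one of its powers is identically $0$. The first lemma adapts Levitzki's classical theorem on semigroups of nilpotent matrices.

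\begin{lemma}\label{lem.levitzki}
Let $E$ be a finite set of endomorphisms of a semilattice of height at most $d$. If every non-empty product of at most $N_d$ elements of $E$ is nilpotent, then every product of $d$ elements of $E$ is identically $0$.
\end{lemma}

\begin{proof}
Call an element $w$ \emph{invariant} if $Tw\le w$ for all $T\in E$. Choose a maximal chain $0=w_0<\dots<w_q=1$ of invariant elements. As $q\le d$, it is enough to show that $Tw_p\le w_{p-1}$ for all $T\in E$ and $1\le p\le q$.

Put $a=w_{p-1}$ and $b=w_p$. A word $x$ in $E$, of length $|x|\geq0$, acts on the interval $[a,b]$ by $\bar x(u)=x(u)\vee a$. These maps preserve $\vee$, and $\overline{xy}=\bar x\bar y$ because $a$ is invariant. By maximality, the only elements $u\in[a,b]$ with $\bar T(u)\le u$ for all $T\in E$ are $a$ and $b$.

Let $x$ be a non-empty word such that $u:=\bar x(b)>a$ and $|x|+d-1\le N_d$. We claim that there is a word $y$ with $|y|\le d-1$ and
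\begin{equation}\label{eq.drop}
a<\overline{xyx}(b)<\bar x(b).
\end{equation}
Set $u_k=\bigvee_{|y|\le k}\bar y(u)$. The sequence $a<u_0\le\dots\le u_d$ has $d+2$ terms, so $u_k=u_{k+1}$ for some $k\le d-1$. Then $u_k$ is invariant and hence equal to $b$. Applying $\bar x$ gives $u=\bigvee_{|y|\le k}\overline{xy}(u)$. Thus $a<\overline{xy}(u)\le u$ for some $y$ with $|y|\le d-1$. The product $xy$ is nilpotent, so $\overline{xy}$ cannot fix $u$. This proves \eqref{eq.drop}.

Suppose now that $\bar T(b)>a$ for some $T\in E$. Starting from $x_1=T$, we use the claim to define words $x_{j+1}=x_jy_jx_j$. Inductively $|x_j|+d-1\le2^{j-1}d$, so the claim applies for $j=1,\dots,d$. We obtain a chain $a<\bar x_{d+1}(b)<\dots<\bar x_1(b)$ with $d+2$ elements, which is impossible. Hence $Tb\le a$ for all $T\in E$.
\end{proof}

We now construct the semilattice to which this will be applied. Fix a non-principal ultrafilter $\omega$ on the positive integers. The words `almost all' refer to $\omega$. Let $V_i$ be a sequence of projective varieties of dimension $d$, possibly over different fields, with polarisations $M_i$ such that $(M_i^d)=1$.

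Let $\calC$ be the set of sequences $A=(A_i)$ of nef classes $A_i\in\calN(V_i)$ such that $\sup_i\Dil(A_i,M_i)<\infty$. For $A,B\in\calC$ we write $A\preceq B$ if there is $c>0$ such that for every $\ep>0$ we have
\[
A_i\le cB_i+\ep M_i\quad\text{for almost all }i .
\]
It is important that $c$ does not depend on $\ep$. This relation is reflexive and transitive. Identifying $A$ and $B$ when $A\preceq B\preceq A$, we obtain a semilattice $\Lambda$. Its least element is the zero sequence, its greatest element is $M=(M_i)$, and $A\vee B=A+B$.

\begin{lemma}\label{lem.height}
The semilattice $\Lambda$ has height at most $d$.
\end{lemma}

\begin{proof}
For $A\in\calC$ and $\ep>0$ we consider the polarisations $A_i^\ep:=A_i+\ep M_i$ and set
\[
P_A(\ep):=\lim_\omega\big((A_i^\ep)^d\big)=\sum_{j=0}^d\binom dj\ep^{j}\lim_\omega(A_i^{d-j}\cdot M_i^{j}).
\]
By (P1) this is a monic polynomial of degree $d$ with finite, non-negative coefficients. Let $\nu(A)\in\{0,\dots,d\}$ be its order of vanishing at $0$. It is enough to show that $A\preceq B$ implies $\nu(A)\ge\nu(B)$, with equality only if $B\preceq A$.

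If $A\preceq B$, there is $c>0$ such that for each $\ep>0$ we have $A_i^\ep\le cB_i^\ep$ for almost all $i$. By (P1) we get $P_A(\ep)\le c^dP_B(\ep)$ for all $\ep>0$, and so $\nu(A)\ge\nu(B)$.

Suppose also that $\nu(A)=\nu(B)$. Then there is $c'$ with $P_B(\ep)<c'P_A(\ep)$ for all $\ep\in(0,1]$. For each such $\ep$ and almost all $i$, (P2) and (P1) give
\[
\Dil(B_i^\ep,A_i^\ep)\le d\,\frac{\big(B_i^\ep\cdot(A_i^\ep)^{d-1}\big)}{\big((A_i^\ep)^d\big)}
\le d\,c^{d-1}\frac{\big((B_i^\ep)^d\big)}{\big((A_i^\ep)^d\big)}\le d\,c^{d-1}c'=:c'' .
\]
Thus $B_i\le c''A_i+c''\ep M_i$ for almost all $i$. Since $c''$ does not depend on $\ep$, we conclude that $B\preceq A$.
\end{proof}

Let $f_i$ be dominant rational self-maps of $V_i$ and let $r_i\ge\|f_i\|_{M_i}$. The linear maps $T_i=r_i^{-1}f_i^*$ preserve nef classes and the order, and they satisfy $T_iM_i\le M_i$. They therefore induce an endomorphism $T$ of $\Lambda$.

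\begin{lemma}\label{lem.nilpotent}
If $\lim_\omega\lambda(f_i)/r_i=0$, then $T$ is nilpotent.
\end{lemma}

\begin{proof}
Set $b_i(n)=(T_i^nM_i\cdot M_i^{d-1})$. This is non-increasing in $n$ and $b_i(0)=1$. By \eqref{eq.degnorm} we have $b_i(n)^{1/n}\to\lambda(f_i)/r_i$ as $n\to\infty$. If $\lim_\omega b_i(d)=0$, then $T^dM\preceq0$ by (P2) and $T$ is nilpotent. We assume that $\lim_\omega b_i(d)>0$ and derive a contradiction.

By Lemma \ref{lem.height}, two consecutive terms of $M\succeq TM\succeq\dots\succeq T^{d+1}M$ agree in $\Lambda$. Applying a power of $T$, we get $T^dM\preceq T^{d+1}M$. Let $c$ be the constant in this relation, and choose $\theta>0$ with $\theta\le1/(2c)$ and $\theta<\lim_\omega b_i(d)$. For almost all $i$ we then have
\begin{equation}\label{eq.recursion}
b_i(d)\ge\theta\quad\text{and}\quad T_i^dM_i\le c\,T_i^{d+1}M_i+\tfrac12\theta^dM_i .
\end{equation}

Fix such an $i$. We show by induction that $b_i(n+1)\ge\theta\, b_i(n)$ for all $n\ge0$. For $n<d$ this holds because $b_i(n+1)\geq b_i(d)\ge\theta$ and $b_i(n)\le1$. For $n\ge d$, we apply $T_i^{n-d}$ to the second inequality in \eqref{eq.recursion} and intersect with $M_i^{d-1}$. Together with the inductive hypothesis this gives
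\[
b_i(n)\le c\,b_i(n+1)+\tfrac12\theta^d\,b_i(n-d)\le c\,b_i(n+1)+\tfrac12b_i(n).
\]
Hence $b_i(n+1)\ge b_i(n)/(2c)\ge\theta\, b_i(n)$, as claimed. It follows that $\lambda(f_i)/r_i\ge\theta$ for almost all $i$, contrary to our hypothesis.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.key}]
Suppose that the statement fails for some $d$ and $\eta$. Then for each $i\geq1$ we can find $V_i$, $M_i$, $S_i$, $t_i$ and maps $s_{i,1},\dots,s_{i,d}\in S_i$ such that
\[
\|S_i\|_{M_i}\le t_i,\qquad \frakr_{N_d}(S_i)\le t_i/i,\qquad \|s_{i,d}\circ\dots\circ s_{i,1}\|_{M_i}>\eta\, t_i^d .
\]
Rescaling $M_i$ does not affect these conditions, so we assume that $(M_i^d)=1$ and form the semilattice $\Lambda$. For $1\le j\le d$, let $T^{(j)}$ be the endomorphism induced by the maps $t_i^{-1}s_{i,j}^*$.

For $1\le k\le N_d$, a product of $k$ of these endomorphisms is induced by maps $t_i^{-k}f_i^*$ with $f_i\in S_i^k$. Since $\lambda(f_i)/t_i^k\le i^{-k}$, the product is nilpotent by Lemma \ref{lem.nilpotent}. Lemmas \ref{lem.levitzki} and \ref{lem.height} now give $T^{(1)}\cdots T^{(d)}M\preceq0$. In particular
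\[
t_i^{-d}(s_{i,d}\circ\dots\circ s_{i,1})^*M_i\le\eta M_i
\]
for almost all $i$, which is a contradiction.
\end{proof}

To apply the proposition we need a polarisation adapted to $S$. The next lemma plays the role of the Rota--Strang norm combined with John's ellipsoid theorem. Given a polarisation $H$ and $t>\frakR(S)$, let $\calK_t\subset\calN(V)$ be the convex hull of the classes $t^{-n}f^*H$ with $n\ge0$ and $f\in S^n$.

\begin{lemma}\label{lem.john}
There is a polarisation $M\in\calK_t$ such that $A\le3dM$ for all $A\in\calK_t$. It satisfies $\|S\|_M\le3dt$.
\end{lemma}

\begin{proof}
Every class in $\calK_t$ is a polarisation. Since $t>\frakR(S)$, these classes are bounded above by a fixed multiple of $H$, so $v=\sup_{A\in\calK_t}(A^d)$ is finite. Choose $M\in\calK_t$ with $(M^d)\ge ev/3$, where $e$ is the base of the natural logarithm. For $A\in\calK_t$, convexity and (P1) give
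\[
v\ge\Big(\big(\tfrac1dA+\tfrac{d-1}dM\big)^d\Big)\ge\big(\tfrac{d-1}d\big)^{d-1}(A\cdot M^{d-1})\ge e^{-1}(A\cdot M^{d-1}).
\]
Hence $(A\cdot M^{d-1})\le3(M^d)$, and $A\le3dM$ by (P2). The last assertion follows because $t^{-1}s^*M\in\calK_t$ for all $s\in S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.rational}]
Write $R=\frakR(S)$ and $N=N_d$. Lemma \ref{lem.john} with $t=2R$ gives a polarisation $M$ with $\|S\|_M\le6dR$. Let $\ep=\ep(d,\eta)$ for $\eta=\frac12(6d)^{-d}$, where we may assume that $\ep<1$. If $\frakr_N(S)\le6d\ep R$, then Proposition \ref{prop.key} gives $\|S^d\|_M\le R^d/2$, contradicting \eqref{eq.fekete}. Therefore
\[
\frakR(S)\le\ep^{-1}\frakr_N(S)
\]
for every bounded set $S$. Given $k\ge N$, we apply this to $S^n$ with $n=\lfloor k/N\rfloor\ge k/(2N)$ and obtain
\[
R^n\le\ep^{-1}\frakr_N(S^n)\le\ep^{-1}\frakr_k(S)^n .
\]
The theorem follows with $C_d=2N\log(1/\ep)$.
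\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.growth}]
The lower bound follows from \eqref{eq.degnorm} and \eqref{eq.fekete}. For the upper bound, we first find $\kappa=\kappa(d)\geq2$ such that
\begin{equation}\label{eq.CH}
\|S^d\|_H\le\max_{0\le n<d}\big(\kappa\,\frakR(S)\big)^{d-n}\|S^n\|_H
\end{equation}
for all bounded sets $S$ and all polarisations $H$. This is an inequality of Cayley--Hamilton type. It should be compared with \cite[Thm.~A]{bochi} for matrices, and with the inequalities for a single map considered in \cite{SC,xie}.

Let $\eta=(6d)^{-1}(3d)^{-d}$, $\kappa=\max\{2,1/\ep(d,\eta)\}$ and $t=\kappa\,\frakR(S)$. Let $M\in\calK_t$ be given by Lemma \ref{lem.john}. Proposition \ref{prop.key}, with $3dt$ in place of $t$, gives $\|S^d\|_M\le t^d/(6d)$. If $n\ge d$ and $f\in S^n$, we write $f=g\circ h$ with $g\in S^{n-d}$ and $h\in S^d$ to get
\begin{equation}\label{eq.half}
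t^{-n}f^*H=t^{-d}h^*\big(t^{-(n-d)}g^*H\big)\le3d\,t^{-d}h^*M\le\tfrac12M .
\end{equation}
If $n<d$ and $f\in S^n$, then $t^{-n}f^*H\le\beta H$, where $\beta=\max_{0\le j<d}t^{-j}\|S^j\|_H$. Since $M$ is a convex combination of classes of these two kinds, we have $M\le\beta H+\frac12M$, that is, $\frac12M\le\beta H$. Now \eqref{eq.half} with $n=d$ gives \eqref{eq.CH}.

Changing the polarisation only affects the constant $c$ in the theorem. By Lemma \ref{lem.john} we may therefore assume that $\|S\|_H\le6d\,\frakR(S)$. The sequence $u(n)=\|S^n\|_H/\frakR(S)^n$ is then submultiplicative, with $u(0)=1$ and $u(1)\le6d$. Applying \eqref{eq.CH} to $S^m$ gives $u(dm)\le\kappa^d\max_{0\le j<d}u(jm)$, and this is trivially true for $m=0$ too. Taking $m=\lfloor n/d\rfloor$ and $Q=(6d\kappa)^d$, we obtain
\[
u(n)\le Q\max_{0\le k\le(1-1/d)n}u(k)\quad\text{for all }n\ge1 .
\]
Choose $a_d>0$ with $Q(1-1/d)^{a_d}\le1$. By induction $u(n)\le Qn^{a_d}$ for all $n\geq1$, and the theorem follows from \eqref{eq.degnorm}.
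\end{proof}

\section{Dilations as degrees}\label{sec.out}

In this section $\G$ is a group as in Theorem \ref{thm.out}. We deduce that theorem from the following result.

\begin{proposition}\label{prop.degree}
There exist a complex projective variety $V$ of positive dimension, an ample class $H$, a constant $c\geq1$ and birational self-maps $f_\phi$ of $V$ for $\phi\in\Out(\G)$, such that $f_{\phi\psi}=f_\psi\circ f_\phi$ and
\[
c^{-1}\|\phi\|\le\deg_Hf_\phi\le c\,\|\phi\|\quad\text{for all }\phi,\psi\in\Out(\G).
\]
\end{proposition}

We need two lemmas. The first uses a standard deformation of the Tits representation. The degree of a matrix with entries in $\C[z]$ is the largest degree of an entry.

\begin{lemma}\label{lem.rep}
There exist $m\geq1$, $c_0>0$ and a homomorphism $\rho:\G\to\GL_m(\C[z])$ such that $\deg\rho(g)\ge c_0|g|-c_0^{-1}$ for all $g\in\G$.
\end{lemma}

\begin{proof}
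The property passes to undistorted subgroups, so we may assume that $\G$ is a right-angled Coxeter group with standard generators $s_1,\dots,s_m$. Write $i\sim j$ if $s_i$ and $s_j$ do not commute. Let $s_i$ act on $v\in\C[z]^m$ by replacing $v_i$ with $-v_i$, and $v_j$ with $v_j+zv_i$ for each $j\sim i$. These maps are involutions, and commuting generators give commuting maps. So they define a homomorphism $\rho$.

Let $g=s_{i_n}\cdots s_{i_1}$ be a reduced word with $n\geq1$. We apply its letters one at a time to $(1,\dots,1)$, and let $x_p\in\R[z]$ be the $i_p$th coordinate just before $s_{i_p}$ is applied. We claim that $x_p$ has positive leading coefficient, and that $\deg x_p>\deg x_q$ whenever $q<p$ and either $i_q=i_p$ or $i_q\sim i_p$.

We argue by induction on $p$. If the index $i_p$ has not occurred before, then $x_p=1+z\sum x_q$, where the sum is over $q<p$ with $i_q\sim i_p$, and the claim follows. Otherwise, let $p'$ be its last earlier occurrence. Then $x_p=-x_{p'}+z\sum x_q$, where the sum is over $p'<q<p$ with $i_q\sim i_p$. This sum is non-empty because the word is reduced, and each of its terms has larger degree than $x_{p'}$. Hence $x_p$ has positive leading coefficient, and its degree exceeds that of $x_{p'}$ and of each term in the sum. The indices $q<p'$ are covered by the claim for $p'$.

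Some generator occurs at least $n/m$ times. So if $x_p$ has the largest degree, then $\deg x_p\ge n/m-1$. By the claim, no later letter changes the $i_p$th coordinate. Thus $-x_p$ is a coordinate of $\rho(g)(1,\dots,1)$, and $\deg\rho(g)\ge n/m-1$.
\end{proof}

\begin{lemma}\label{lem.affine}
Let $Y\subset\C^q$ be an affine variety of dimension $d\geq1$, let $V\subset\mathbb P^q$ be its closure, and let $H$ be the hyperplane class. Let $f$ be an automorphism of $Y$.
\begin{enumerate}
\item If $f$ is given by polynomials of degree at most $k$, then $\deg_Hf\le k(H^d)$.
\item If $\xi:\C\to Y$ is a polynomial map, then $\deg(f\circ\xi)\le\deg_Hf\cdot\deg\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) the map $f$ is defined by sections of $\mathcal O_V(k)$, so $f^*H\le kH$ and we apply (P1).

For (2), let $u$ be a coordinate function of $f$ and let $k=\deg_Hf$. Let $\tilde V$ be the normalisation of $V$ and let $H_\infty$ be the pullback to $\tilde V$ of the hyperplane at infinity. It is an ample effective divisor, and $u$ has poles only along its components. Suppose that $u$ has a pole of order $a$ along the component $P$. On a model over $\tilde V$ that resolves $f$, the pullback by $f$ of the hyperplane at infinity contains the strict transform of $P$ with multiplicity at least $a$. Hence $k\ge a(P\cdot H^{d-1})\ge a$.

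By normality, $u$ is therefore a global section of $\mathcal O_{\tilde V}(kH_\infty)$. Such a section has bounded Fubini--Study norm, which means that $|u(y)|=O((1+|y|)^k)$ on $Y$. So the polynomial $u\circ\xi$ has degree at most $k\deg\xi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.degree}]
Let $\rho$, $m$ and $c_0$ be given by Lemma \ref{lem.rep}. By a theorem of Procesi \cite[Thm.~3.4]{procesi}, the algebra of conjugation invariant polynomials on tuples of complex $m\times m$ matrices is generated by the traces of products of length less than $2^m$. By homogeneity, the trace of a product of length $n$ is a polynomial of degree at most $n$ in these generators. Let $\calF\subset\G$ be the ball of radius $2^m$. For a homomorphism $\sigma:\G\to\GL_m(\C)$, set $\chi(\sigma)=(\tr\sigma(h))_{h\in\calF}\in\C^\calF$. Then for every $g\in\G$ there is a polynomial $p_g$ such that
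\begin{equation}\label{eq.procesi}
\deg p_g\le|g|\quad\text{and}\quad\tr\sigma(g)=p_g(\chi(\sigma))\ \text{ for all }\sigma .
\end{equation}

Let $Z$ be the Zariski closure of the image of $\chi$. By \eqref{eq.procesi}, each $\phi\in\Out(\G)$ induces a polynomial automorphism $\hat\phi$ of $Z$, determined by $\hat\phi(\chi(\sigma))=\chi(\sigma\circ\phi)$. It permutes the irreducible components $Z_1,\dots,Z_l$ of $Z$, say $\hat\phi(Z_j)=Z_{\pi(j)}$. We define an automorphism $f_\phi$ of the affine variety $Y=Z_1\times\dots\times Z_l$ by $f_\phi(y)_{\pi(j)}=\hat\phi(y_j)$. Then $f_{\phi\psi}=f_\psi\circ f_\phi$. Let $V$ and $H$ be associated to $Y\subset(\C^\calF)^l$ as in Lemma \ref{lem.affine}.

We first bound $\|\phi\|$ in terms of the finitely many elements of $\calF$. Let $k_\phi\ge0$ be the largest degree of the polynomials $\tr\rho(\phi(h))\in\C[z]$ with $h\in\calF$. Take $g\in\G$ and put $B=\rho(\phi(g))$. Applying \eqref{eq.procesi} to the specialisations of $\rho\circ\phi$ gives $\deg\tr(B^j)\le j|g|k_\phi$ for all $j\ge1$. By Newton's identities, the $j$th coefficient of the characteristic polynomial of $B$ satisfies the same bound. The Cayley--Hamilton theorem then gives $\deg(B^n)\le n|g|k_\phi+O(1)$ as $n\to\infty$. By Lemma \ref{lem.rep} it follows that $c_0\,\ell[\phi(g)]\le|g|k_\phi$. Replacing $g$ by its powers, we conclude that
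\begin{equation}\label{eq.finite}
c_0\|\phi\|\le k_\phi .
\end{equation}

The curve $z\mapsto\chi(\rho_z)$ given by the specialisations of $\rho$ lies in a component of $Z$, say $Z_1$. It is non-constant by \eqref{eq.finite} for the identity, so $\dim V\ge1$. Fix points $y_j\in Z_j$ and set $\xi(z)=(\chi(\rho_z),y_2,\dots,y_l)$. The polynomials $\tr\rho(\phi(h))$ with $h\in\calF$ are among the coordinates of $f_\phi\circ\xi$. So Lemma \ref{lem.affine} (2) and \eqref{eq.finite} give $c_0\|\phi\|\le\deg_Hf_\phi\cdot\deg\xi$, which is the lower bound.

For the upper bound, let $\G$ act properly and cocompactly on a $\CAT(0)$ space. Every element either fixes a point or has an axis \cite[Ch.~II.6]{BH}. After conjugating, this point or axis is within a uniform distance of a base point. Hence there is $c_1$ such that every $g\in\G$ is conjugate to an element of length at most $c_1\ell[g]+c_1$. In particular the positive values of $\ell$ have a minimum, and so $\|\phi\|\ge1$. For $h\in\calF$ it follows that $\phi(h)$ is conjugate to an element of length $O(\|\phi\|)$. Traces are invariant under conjugation, so by \eqref{eq.procesi} the map $f_\phi$ is given by polynomials of degree $O(\|\phi\|)$. We conclude by Lemma \ref{lem.affine} (1).
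\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.out}]
Let $S'=\{f_\phi:\phi\in S\}$, so that $(S')^n=\{f_\phi:\phi\in S^n\}$. Proposition \ref{prop.degree} gives $\lambda(f_\phi)=\lambda(\phi)$ for all $\phi$, as well as $\frakR(S')=\frakR(S)$. The variety $V$ depends only on $\G$, so the result follows from Theorems \ref{thm.rational} and \ref{thm.growth} applied to $S'$.
\end{proof}

\section{Returning to Teichm\"uller space and Outer space}\label{sec.teich}

In this section we prove Theorems \ref{thm.main} and \ref{thm.displacement}. The metrics in \eqref{eq.metrics} only involve simple curves, whereas $\|\phi\|$ involves all conjugacy classes. To compare them we follow \cite{CR} and use the next result.

\begin{theorem}[Breuillard--Fujiwara {\cite[Thm.~1.4]{BF}}]\label{thm.BF}
There is an absolute constant $K_0$ such that $L_Y(S)\le\frakd_2(S)+K_0\delta$ for every finite set $S$ of isometries of a geodesic $\delta$-hyperbolic space $Y$.
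\end{theorem}

\begin{lemma}\label{lem.orbit}
Let $X$ and $G$ be as in Theorem \ref{thm.main}, and let $\G$ be $\pi_1(\Sigma)$ or $F_r$ accordingly. For each $x\in X$, the difference $d_X(x,\phi x)-\log\|\phi^{-1}\|$ is bounded independently of $\phi\in G$.
\end{lemma}

\begin{proof}
For Outer space this holds because $\ell_x$ and $\ell$ agree up to a bounded factor.

For Teichm\"uller space, the functions $\Ext_x^{1/2}$, $\ell_x$ and $\ell$ agree on curves up to bounded factors. Indeed, the first two extend to positive continuous homogeneous functions on the space of non-zero measured laminations, whose projectivisation is compact. The last two are comparable because the simple closed geodesics stay in a compact part of $x$. By \eqref{eq.metrics}, it is therefore enough to show that $\|\phi\|$ is comparable to
\[
\|\phi\|_{\rm s}:=\sup_{\gamma\text{ a curve}}\frac{\ell[\phi(\gamma)]}{\ell[\gamma]} .
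\]
Clearly $\|\phi\|_{\rm s}\le\|\phi\|$, and a curve minimising $\ell$ shows that $\|\phi\|_{\rm s}\ge1$.

Represent a standard generating set $\calA$ of $\G$ by simple loops that meet only at the base point. Write $a^-$ and $a^+$ for the initial and terminal ends of the loop $a$. We orient the loops so that their ends appear around the base point in consecutive blocks: one of the form $(a^-,b^-,a^+,b^+)$ for each handle, and one of the form $(a^-,a^+)$ for each puncture. Among the four ends of two distinct loops $a,b\in\calA$, the end $a^+$ is then adjacent to $b^-$, and $b^+$ is adjacent to $a^-$. So $ab$ is freely homotopic to a simple loop.

We may assume that the word metric comes from $\calA\cup\calA^{-1}$. Its Cayley graph $Y$ is $\delta$-hyperbolic for some $\delta$. Choose an automorphism representing $\phi$. By the triangle inequality and Theorem \ref{thm.BF},
\[
\|\phi\|\le L_Y(\phi(\calA))\le K_0\delta+\max\big\{\ell[\phi(a)],\,\ell[\phi(ab)] : a,b\in\calA,\ a\ne b\big\}.
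\]
Each of the finitely many classes $a$ and $ab$ is a curve, a loop around a puncture, or trivial. In the first case its image under $\phi$ has length $O(\|\phi\|_{\rm s})$, and in the other two its image has bounded length. Hence $\|\phi\|=O(\|\phi\|_{\rm s})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Let $S'$ be the image of $S^{-1}$ in $\Out(\G)$. Lemma \ref{lem.orbit} gives $\frakD_X(S)=\log\frakR(S')$ and $\frakd_k(S)=\log\frakr_k(S')$. The upper bounds in (1) and (2) now follow from Theorem \ref{thm.out}. The lower bounds follow from the subadditivity of $n\mapsto\max_{g\in S^n}d_X(x,gx)$.
\end{proof}

We move on to Theorem \ref{thm.displacement}. The main step is a converse to (T1). Recall that $D=\dim\calT$ and that $K$ is the constant in (T2), and put $B=(D+1)K^D$.

\begin{proposition}\label{prop.helly}
Let $U$ be a finite set of weighted curves with $i(\alpha,\beta)\le1$ for all $\alpha,\beta\in U$. Then there is $y\in\calT$ with $\Ext_y(\alpha)\le B$ for all $\alpha\in U$.
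\end{proposition}

\begin{proof}
We first consider a subset $W=\{w_1\gamma_1,\dots,w_q\gamma_q\}$ of $U$ with $q\le D+1$, for which we use a variant of Thurston's rectangle construction. Realise the $\gamma_j$ pairwise in minimal position and without triple points. Thicken them to annuli $Q_j$ that overlap in one rectangle for each crossing. Give each rectangle of $Q_j\cap Q_k$ a flat metric of width $w_j$ across $Q_j$ and width $w_k$ across $Q_k$. Give the rest of $Q_j$ a flat metric of width $w_j$ and total length $1/w_j$. Then $Q_j$ is a flat cylinder of height $w_j$ and circumference $1/w_j+\sum_{k\ne j}w_k\,i(\gamma_j,\gamma_k)$. Extend this to a piecewise flat metric on the closed surface obtained by filling in the punctures. The resulting point $y_W\in\calT$ satisfies
\begin{equation}\label{eq.few}
\Ext_{y_W}(w_j\gamma_j)\le1+\sum_{k\ne j}i(w_j\gamma_j,w_k\gamma_k)\le D+1 .
\end{equation}

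We now give an argument of Helly type. Let $P_0$ be the finite set of the points $y_W$, and let $P_{j+1}$ be the union of the geodesics from points of $P_0$ to points of $P_j$. The set $P_D$ is bounded, so it lies in a Euclidean simplex $\Delta\subset\R^D\cong\calT$.

Suppose that the proposition fails. Then the open sets $O_\alpha=\{y:\Ext_y(\alpha)>B\}$ with $\alpha\in U$ cover $\Delta$. Triangulate $\Delta$ so finely that the closed star of each vertex $v$ lies in $O_{\alpha(v)}$ for some $\alpha(v)\in U$. For a simplex $\sigma$ of this triangulation, let $b_\sigma$ be its barycentre and let $W(\sigma)$ be the set of $\alpha(v)$ with $v$ a vertex of $\sigma$. This set has at most $D+1$ elements. We define a continuous map $h:\Delta\to P_D\subset\Delta$ by induction on skeleta. It sends $b_\sigma$ to $y_{W(\sigma)}$, and for $z\in\partial\sigma$ it sends the segment from $b_\sigma$ to $z$ at constant speed onto the geodesic from $y_{W(\sigma)}$ to $h(z)$.

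Any $z\in\Delta$ lies in the convex hull of $b_{\sigma_0},\dots,b_{\sigma_D}$ for some flag of simplices $\{v\}=\sigma_0\subsetneq\dots\subsetneq\sigma_D$. The weighted curve $\alpha(v)$ belongs to every $W(\sigma_j)$. By \eqref{eq.few}, (T2) and induction on $j$, its extremal length is at most $(D+1)K^j$ on the image under $h$ of the convex hull of $b_{\sigma_0},\dots,b_{\sigma_j}$. Hence $h(z)\notin O_{\alpha(v)}$, whereas $z\in O_{\alpha(v)}$. So $h$ has no fixed point, contradicting Brouwer's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.displacement}]
Consider a non-empty family of points $x_j\in\calT$ and numbers $r_j\ge0$ with $d_{\rm T}(x_j,x_k)\le r_j+r_k$. Let $U_j$ be the set of weighted curves $\alpha$ with $\Ext_{x_j}(\alpha)=e^{-2r_j}$, and let $U=\bigcup_jU_j$. For $\alpha\in U_j$ and $\beta\in U_k$, (T1) and \eqref{eq.metrics} give
\[
i(\alpha,\beta)^2\le\Ext_{x_j}(\alpha)\Ext_{x_j}(\beta)\le e^{-2r_j}e^{2d_{\rm T}(x_j,x_k)}e^{-2r_k}\le1 .
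\]
By Proposition \ref{prop.helly}, the closed sets $\{y:\Ext_y(\alpha)\le B\}$ with $\alpha\in U$ have the finite intersection property. The intersection corresponding to a finite filling collection of curves is compact. Indeed, a bound on extremal length gives a bound on hyperbolic length, and the total hyperbolic length of a filling collection is a proper function on $\calT$. So there is $y\in\calT$ with $\Ext_y(\alpha)\le B$ for all $\alpha\in U$. Every curve has a multiple in $U_j$, so \eqref{eq.metrics} gives $d_{\rm T}(x_j,y)\le r_j+\delta$ for all $j$, where $\delta=\frac12\log B$. Thus $X=(\calT,d_{\rm T})$ is coarsely injective.

Now let $S=S^{-1}$ be finite. By Theorem \ref{thm.main} it is enough to prove that
\begin{equation}\label{eq.LD}
L_X(S)\le\frakD_X(S)+2\delta .
\end{equation}
We use Dress's averaging argument from the theory of injective hulls, see \cite[Sec.~3]{lang}. Fix $t>\frakD_X(S)$. Let $\mathcal U$ be the set of functions $u:X\to\R$ such that
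\[
u(z)+u(z')\ge d_{\rm T}(z,z')\quad\text{and}\quad|u(sz)-u(z)|\le t
\]
for all $z,z'\in X$ and $s\in S$. Such functions are non-negative.

Fix $x\in X$. There is $c\geq0$ with $d_{\rm T}(x,gx)\le t|g|_S+2c$ for all $g\in\langle S\rangle$. Since $S$ is symmetric, we get $d_{\rm T}(gx,g'x)\le t|g|_S+t|g'|_S+2c$ for all $g,g'\in\langle S\rangle$. It follows that
\[
z\mapsto\inf_{g\in\langle S\rangle}\big(d_{\rm T}(z,gx)+t|g|_S+c\big)
\]
belongs to $\mathcal U$. The pointwise infimum of a chain in $\mathcal U$ lies in $\mathcal U$, so by Zorn's lemma $\mathcal U$ has a minimal element $u$.

Put $u^*(z)=\sup_{z'}(d_{\rm T}(z,z')-u(z'))$. For all $z,z'\in X$ and $s\in S$ we have
\[
u^*(z)\le u(z),\qquad u^*(z)+u(z')\ge d_{\rm T}(z,z'),\qquad |u^*(sz)-u^*(z)|\le t .
\]
Hence $(u+u^*)/2\in\mathcal U$, and $u=u^*$ by minimality. Coarse injectivity gives a point $y$ with $d_{\rm T}(y,z)\le u(z)+\delta$ for all $z\in X$. Therefore $u(y)=u^*(y)\le\delta$, and
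\[
d_{\rm T}(y,sy)\le u(y)+u(sy)\le2\delta+t\quad\text{for all }s\in S .
\]
Letting $t$ decrease to $\frakD_X(S)$ proves \eqref{eq.LD}.
\end{proof}

\begin{remark}\label{rmk.example}
The assumption $S=S^{-1}$ cannot be removed. Let $\Sigma$ be closed of genus $2$ and let $\iota$ be an involution exchanging the two sides of a separating curve. Let $g$ be supported on one side and pseudo-Anosov there. Put $h=\iota g\iota$ and $S=\{g^m\iota,g^{-m}\iota\}$ for $m\geq1$. Each element of $S^{2n}$ has the form $g^{mp}h^{mq}$ with $|p|,|q|\le n$, and so it has stable length $m\max\{|p|,|q|\}\ell_X[g]$. Squaring words of odd length, we find that $\frakd_k(S)\le m\ell_X[g]/2$ for all $k$. On the other hand $(g^m\iota)(g^{-m}\iota)^{-1}=g^{2m}$, so $L_X(S)\ge m\ell_X[g]$. The difference is unbounded as $m\to\infty$.

The same example works in the Riemannian product $X=\mathbb H^2\times\mathbb H^2$, with $\iota$ exchanging the factors and $g$ a hyperbolic isometry of one of them. There it gives $\frakd_k(S)\le m\ell_X[g]/\sqrt2$ and $L_X(S)\geq m\ell_X[g]$. So for general finite sets the multiplicative constant in \cite[Prop.~1.6]{BF} cannot be taken to be $1$, contrary to the suspicion expressed after that statement.
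\end{remark}

\end{document}
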